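\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{otherthm}{Theorem}[section]
\newtheorem{prop}[otherthm]{Proposition}
\newtheorem{lemma}[otherthm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[otherthm]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}

\title[Compact center foliations are uniformly compact]{Partially hyperbolic diffeomorphisms with a compact center foliation: uniform compactness and dynamical coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an invariant center foliation of a partially hyperbolic $C^1$-diffeomorphism of a closed manifold is uniformly compact as soon as all its leaves are compact. We assume nothing about the dimensions of the bundles, about recurrence, or about the existence of center stable and center unstable foliations. This answers Pugh's question on the volume of compact center leaves. As a consequence, the theorems of Bohnet and Bonatti on dynamical coherence, shadowing and plaque expansivity hold for every compact invariant center foliation.
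\end{abstract}
\maketitle

\section{Introduction}

A $C^1$-diffeomorphism $f$ of a closed manifold $M$ is \emph{partially hyperbolic} if there is a continuous $Df$-invariant splitting into non-trivial bundles
$$TM=E^s\oplus E^c\oplus E^u$$
such that, for a suitable metric, all unit vectors $v^\sigma\in E^\sigma(x)$ at any point $x$ satisfy
$$\|Df v^s\|<\|Df v^c\|<\|Df v^u\|\quad\text{and}\quad \|Df v^s\|<1<\|Df v^u\|.$$
The bundles $E^s$ and $E^u$ are tangent to invariant foliations. An \emph{invariant center foliation} is a continuous foliation $\cF^c$ with $C^1$-leaves tangent to $E^c$, whose leaves are permuted by $f$. The pair $(f,\cF^c)$ is \emph{dynamically coherent} if there are invariant foliations tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$ which are subfoliated by $\cF^c$.

A foliation is \emph{compact} if all its leaves are compact. It is \emph{uniformly compact} if, in addition, their volumes are bounded, or equivalently if all holonomy groups are finite \cite{E76}. The examples of Sullivan \cite{S76} and of Epstein and Vogt \cite{EV78} show that the two notions differ. Bohnet and Bonatti \cite{BB16} proved that a uniformly compact invariant center foliation is dynamically coherent, and they described the dynamics on its leaf space. Pugh asked whether a compact center foliation is always uniformly compact (see \cite[Problem 48]{RRU07} and \cite{G11}), and \cite{BB16} records this as a conjecture.

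For dynamically coherent diffeomorphisms, the answer was known to be positive in the following cases:
\begin{itemize}
\item $\dim E^c=1$ and $\dim E^s,\dim E^u\le2$, with $E^c$ uniquely integrable (Gogolev \cite{G11});
\item all periodic center leaves have finite holonomy (Carrasco \cite{C15});
\item $\dim E^c=1$ (Carrasco \cite{C14});
\item $\dim E^u=1$ or $\dim E^s=1$ (De Martino and Martinchich \cite{DM20}).
\end{itemize}
Without assuming coherence, Martinchich \cite{M22} treated transitive diffeomorphisms in dimension three. We prove the conjecture in general.

\begin{thm}[Uniform compactness]\label{t.main}
Let $f$ be a partially hyperbolic $C^1$-diffeomorphism of a closed manifold, and let $\cF^c$ be an invariant center foliation all of whose leaves are compact. Then $\cF^c$ is uniformly compact.
\end{thm}

Hence the word ``uniformly'' can be removed from the hypotheses of the main theorems of \cite{BB16}:

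\begin{corol}[Dynamical coherence and quotient dynamics]
Under the hypotheses of Theorem~\ref{t.main}, the pair $(f,\cF^c)$ is dynamically coherent and plaque expansive, and therefore structurally stable in the sense of \cite{HPS77}. The leaf space $M/\cF^c$ is a compact metric space. The homeomorphism induced on it has the shadowing property, and its periodic points are dense in its chain recurrent set.
\end{corol}

The same applies to Bohnet's classification \cite[Theorem 1]{B13}:

\begin{corol}[Codimension one]
Assume in addition that $M$ is connected and that $E^u$ is one-dimensional and orientable. Then $M/\cF^c$ is a torus, and the induced homeomorphism is conjugate to a hyperbolic automorphism.
\end{corol}

The proof has two main parts. In the first, coherence is assumed. We take a minimal invariant set on which the leaves do not vary continuously, and we consider a leaf close to the bad part of this set. The past of the leaf controls its width in the stable direction, and its future controls its width in the unstable direction. So the leaf is close to a single leaf of the bad part, which is a contradiction.

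Without coherence this argument fails: the iterates of a leaf could converge to a well-behaved attractor while spreading over many of its leaves. In the second part we exclude this for leaves without holonomy, by a counting argument. This gives coherence on a dense set, and then everywhere.

Several tools come from earlier work. Passing to smaller and smaller bad sets is Epstein's method \cite{E72}, and Carrasco \cite{C15} combined it with shadowing near the last bad set. We use Montgomery's theorem as in \cite{E76,C15}. Our projection distances and their expansion (Lemma~\ref{l.transport}) are adapted from \cite{BB16}, with paths in place of holonomy covers. Attractors saturated by center and unstable leaves play a role in \cite{DM20}. The count is modelled on the classical fact that, in a hyperbolic attractor, unstable volume grows like the number of distinguishable orbits.

\medskip
\textbf{Organization.} Section~\ref{s.prelim} collects facts on compact foliations, and Section~\ref{s.distances} introduces the projection distances. Section~\ref{s.cu} defines the attractors on which we argue by induction. The coherent case is treated in Sections~\ref{s.coherent} and~\ref{s.volume}, and the counting argument in Section~\ref{s.counting}. Theorem~\ref{t.main} is proved in Section~\ref{s.proof}. Section~\ref{s.comments} lists what remains open.

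\section{Preliminaries from foliation theory}\label{s.prelim}

From now on $f$ and $\cF^c$ are as in Theorem~\ref{t.main}. For $\sigma=s,c,u$, let $d^\sigma$ be the distance along the corresponding leaves and $W^\sigma_\rho(x)$ the closed $d^\sigma$-ball of radius $\rho$. We put $W^\sigma_\rho(A)=\bigcup_{x\in A}W^\sigma_\rho(x)$, and $B(A,\rho)$ is the closed $\rho$-neighborhood of $A$ in $M$. Unless otherwise stated, a \emph{leaf} is a center leaf, and a set is \emph{saturated} if it is a union of center leaves. The leaf through $x$ is $L_x$. A \emph{center path} is a continuous path in one leaf.

The ball $W^\sigma_\rho(x)$ depends continuously on $x$, and its volume lies between two positive constants depending only on $\rho$. In particular, the volumes of the leaves are bounded below. Also, if $x_k\to x$, then every point of $L_x$ is a limit of points of $L_{x_k}$.

\begin{defn}
A compact saturated set $Z$ is \emph{Hausdorff at a leaf} $L\subset Z$ if $L_{x_k}\to L$ in the Hausdorff distance whenever $x_k\in Z$ converges to a point of $L$. It is a \emph{Hausdorff set} if this holds at all its leaves.

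A leaf $L$ of $M$ is \emph{$\delta$-thin over} a Hausdorff set $Y$ if $L\subset B(S,\delta)$ for some leaf $S\subset Y$.
\end{defn}

A single leaf is a Hausdorff set. So are finite unions and compact saturated subsets of Hausdorff sets. On a Hausdorff set, $x\mapsto L_x$ is uniformly continuous. It follows that the union of the leaves that are $\delta$-thin over $Y$ is closed.

\begin{otherthm}[Epstein \cite{E72,E76}; see also {\cite[Section 2]{C15}}]\label{t.epstein}
The function $x\mapsto\vol(L_x)$ is lower semicontinuous. If $Z$ is compact and saturated, then the union $Z^{\reg}$ of the leaves with trivial holonomy in $Z$ is open and dense in $Z$. Each of these leaves has a saturated neighborhood in $Z$ on which the foliation is a product.
\end{otherthm}

We call the leaves of $Z^{\reg}$ \emph{regular} in $Z$. The set $Z$ is Hausdorff at every regular leaf.

\begin{otherthm}[Montgomery \cite{Mo37}, in the form given in \cite{E76}]\label{t.montgomery}
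A group of homeomorphisms of a connected manifold is finite if all its orbits are finite.
\end{otherthm}

\section{Projection distances}\label{s.distances}

Holonomy covers are not available until finiteness of the holonomy is known. We therefore compare two leaves by moving along both at the same time.

\subsection{Local product structure}

The following lemma holds for every invariant center foliation.

\begin{lemma}[{\cite[Section 4.1]{BB16}}]\label{l.product}
There are $C\ge1$ and $0<r_0\le1$ such that, whenever $d(x,y)\le r_0/C$, there is exactly one pair $(z,w)$ with
$$z\in W^c_{r_0}(x),\qquad w\in W^s_{r_0}(z)\cap W^u_{r_0}(y).$$
The distances $d^c(x,z)$, $d^s(z,w)$ and $d^u(w,y)$ are at most $Cd(x,y)$. The same holds with $s$ and $u$ exchanged.
\end{lemma}

We may assume that center balls of radius $r_0$ lie in plaques. By uniqueness, $(z,w)$ depends continuously on $(x,y)$.

The lemma only involves the three foliations. So, after replacing $f$ by a power, we may assume that
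$$\|Df|_{E^s}\|,\ \|Df^{-1}|_{E^u}\|\le\lambda\le\frac1{2C}.$$
Let $K\geq1$ bound $\|Df^{\pm1}\|$, and fix
$$r=\frac{r_0}{20C^2K},\qquad \mu=\frac r{10CK}.$$
For $d(x,y)\le5Cr$ we call $(z,w)$ the \emph{decomposition} of $(x,y)$, and we write
$$\pi(x,y)=z,\quad [x,y]=w,\quad s(x,y)=d^s(z,w),\quad u(x,y)=d^u(w,y).$$
The pair $(x,y)$ is \emph{aligned} if $\pi(x,y)=x$. Uniqueness gives two properties, valid whenever the pairs involved are within distance $5Cr$:
\begin{itemize}
\item[(P1)] The decomposition does not change if $x$ is replaced by a point of $W^c_{r_0/2}(x)$.
\item[(P2)] The map $f$ sends the decomposition of $(x,y)$ to that of $(fx,fy)$. Hence $s(fx,fy)\le\lambda s(x,y)$ and $u(x,y)\le\lambda u(fx,fy)$.
\end{itemize}

\subsection{Following a center path}

An \emph{admissible path} is a pair $(x_t,y_t)$ of center paths with $d(x_t,y_t)\le r$ for all $t$. For $d(x,y)\le r$, let $\Delta^s(x,y)$ and $\Delta^u(x,y)$ be the suprema of $s$ and of $u$ along all admissible paths starting at $(x,y)$. Put $\Delta=\max(\Delta^s,\Delta^u)$. These \emph{projection distances} are constant along admissible paths.

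Let $d(x,y)\le\mu$. Then $(x,y)$ is joined to $(\pi(x,y),y)$ by an admissible path. If $y_t$ is a center path starting at $y$, its \emph{follower from $x$} is the center path $x_t$ such that $x_0=\pi(x,y)$ and all pairs $(x_t,y_t)$ are aligned. Locally it is given by $x_t=\pi(x_{t_0},y_t)$. So it is unique, and it can be continued as long as $s,u\le r/2$.

If also $\Delta(x,y)\le\mu$, then every center path starting at $y$ can be followed to its end. In that case
\begin{equation}\label{e.follow}
L_y\subset B(L_x,2\Delta(x,y)),\qquad\text{and}\qquad L_y\subset W^s_{\Delta(x,y)}(L_x)\ \text{ if }\Delta^u(x,y)=0 .
\end{equation}
Conversely, thin leaves have small projection distances.

\begin{lemma}\label{l.thin}
Let $Y$ be a Hausdorff set. For every $\eps>0$ there is $\delta>0$ such that $\Delta(x,y)\le\eps$ whenever $d(x,y)\le\delta$ and both $L_x$ and $L_y$ are $\delta$-thin over $Y$.
\end{lemma}

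\begin{proof}
Otherwise there are $x_k,y_k\to p\in Y$ with $1/k$-thin leaves and $\Delta(x_k,y_k)>\eps$. Since $Y$ is Hausdorff, $L_{x_k}$ and $L_{y_k}$ converge to $L_p$. The leaf $L_p$ is compact and embedded. So there is $0<\eta<\min(\eps,\mu)$ such that points of $L_p$ at distance at most $2\eta$ are at center distance at most $r$.

By the intermediate value theorem and (P1), for large $k$ there is an aligned pair in $L_{x_k}\times L_{y_k}$ with $\max(s,u)=\eta$. A limit of these pairs is a pair in $L_p\times L_p$, at distance at most $2\eta$, with $\max(s,u)=\eta$. Its two points lie in one plaque, so $s=u=0$. This is a contradiction.
\end{proof}

\subsection{The projection distances and the dynamics}

\begin{lemma}\label{l.transport}
Suppose that $d(f^kx,f^ky)\le\mu$ for $0\le k\le n$ and that $\Delta(f^nx,f^ny)\le\mu$. Let $(x_t,y_t)$ be an admissible path starting at $(x,y)$ along which $s\le2C\mu$, and let $(z_t,w_t)$ be its decomposition. Then
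$$d^u(f^nw_t,f^ny_t)\le\Delta^u(f^nx,f^ny),\qquad\text{and so}\qquad u(x_t,y_t)\le\lambda^n\mu .$$
Symmetrically, if the hypotheses hold for $f^{-1}$, with $u\le 2C\mu$ along the path, then $d^s(f^{-n}z_t,f^{-n}w_t)\le\Delta^s(f^{-n}x,f^{-n}y)$ and $s(x_t,y_t)\le\lambda^n\mu$.
\end{lemma}

\begin{proof}
The function $\ell(t)=d^u(f^nw_t,f^ny_t)$ is continuous. By (P2), $f^nz_0=\pi(f^nx,f^ny)$ and $\ell(0)=u(f^nx,f^ny)\le\mu$. As long as $\ell\le2\mu$, the path $(f^nz_t,f^ny_t)$ is admissible and has decomposition $(f^nz_t,f^nw_t)$. During this time $\ell\le\Delta^u(f^nx,f^ny)\le\mu$. So $\ell$ never reaches $2\mu$, and the bound holds for all $t$. The second statement is proved in the same way.
\end{proof}

Taking $x_t$ constant gives the following special case, and its analogue for $f^{-1}$:
\begin{equation}\label{e.pullback}
y\in W^s_\mu(x)\ \text{ and }\ \Delta(f^nx,f^ny)\le\mu\quad\Longrightarrow\quad u(x,\cdot)\le\lambda^n\mu\ \text{ on }W^c_\mu(y).
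\end{equation}

\begin{defn}
A compact invariant saturated set $X$ is \emph{$s$-coherent} if $u(x,y)=0$ implies $\Delta^u(x,y)=0$, for all $x,y\in X$ with $d(x,y)\le r$. It is \emph{$u$-coherent} if $s(x,y)=0$ implies $\Delta^s(x,y)=0$.
\end{defn}

The equation $u(x,y)=0$ says that $y\in W^s_{r_0}(W^c_{r_0}(x))$, and $s(x,y)=0$ says that $y\in W^u_{r_0}(W^c_{r_0}(x))$. Thus $u$-coherence for $f$ is $s$-coherence for $f^{-1}$. We will use the next two lemmas for $f^{-1}$ as well.

\begin{lemma}\label{l.criterion}
Let $X$ be compact, invariant and saturated. Suppose that $u(x,\cdot)$ vanishes near $y$ in $L_y$ whenever $x,y\in X$ and $d^s(x,y)<\mu$. Then $X$ is $s$-coherent. In particular, every invariant Hausdorff set is $s$-coherent and $u$-coherent.
\end{lemma}

\begin{proof}
Along an admissible path in $X$, the set of times where $u=0$ is closed. Let $t_0$ be such a time, and put $z=\pi(x_{t_0},y_{t_0})$. Choose $k$ with $d^s(f^kz,f^ky_{t_0})<\mu$. For $t$ near $t_0$ the hypothesis gives $u(f^kz,f^ky_t)=0$, so $u(x_t,y_t)=0$ by (P2) and (P1). Hence the set is also open.

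If $X$ is Hausdorff and $y\in W^s_\mu(x)$, then $\Delta(f^nx,f^ny)\to0$ by Lemma~\ref{l.thin}. So the hypothesis follows from \eqref{e.pullback}.
\end{proof}

\begin{lemma}\label{l.gluing}
Let $Y$ be an invariant Hausdorff set and $L$ a leaf. Suppose that every point of $L$ has a neighborhood in $L$ contained in $W^s_{r_0}(S)$ for some leaf $S\subset Y$. Then, for every $\delta>0$, the leaf $f^nL$ is $\delta$-thin over $Y$ for all large $n$.
\end{lemma}

\begin{proof}
Cover $L$ by finitely many such neighborhoods $V_i$, with leaves $S_i$. If $V_i$ meets $V_j$, then $f^nS_i$ and $f^nS_j$ have points at distance at most $2\lambda^nr_0$. Their Hausdorff distance therefore tends to $0$. As $L$ is connected, this holds for all $i,j$. Finally, $f^nV_i\subset B(f^nS_i,\lambda^nr_0)$.
\end{proof}

\section{Attractors saturated by center and unstable leaves}\label{s.cu}

A \emph{$cu$-set} is a non-empty compact set $X$ with $f(X)=X$ which is saturated by center leaves and by unstable leaves. The manifold $M$ is an example.

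\begin{lemma}\label{l.attractor}
Let $X$ be a $cu$-set and $d(x,X)\le\mu$. Then $x\in W^s_{Cd(x,X)}(X)$, and $d(fx,X)\le\frac12d(x,X)$. There are only finitely many $cu$-sets.
\end{lemma}

\begin{proof}
Let $b\in X$ be a point nearest to $x$. By Lemma~\ref{l.product}, the ball $W^s_{Cd(x,b)}(x)$ meets $W^u_{r_0}(W^c_{r_0}(b))\subset X$. This gives the first two claims. They imply that every invariant subset of $B(X,\mu)$ lies in $X$. So distinct $cu$-sets are at Hausdorff distance more than $\mu$, and finiteness follows by compactness.
\end{proof}

Let $L$ be a regular leaf of a $cu$-set $X$. We define its \emph{limit set} by
$$\Omega_X(L)=\{\lim f^{n_k}x_k\;:\;x_k\in X,\ d(x_k,L)\to0,\ n_k\to+\infty\}.$$
For every neighborhood $N$ of $\Omega_X(L)$, there is a neighborhood $U$ of $L$ in $X$ such that $f^nU\subset N$ for all large $n$. The limit set is always coherent on one side, even if $X$ is not.

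\begin{lemma}\label{l.limit}
The set $\Omega_X(L)$ is a $u$-coherent $cu$-set.
\end{lemma}

\begin{proof}
It is non-empty, compact and invariant. Let $p=\lim p_k$, with $p_k=f^{n_k}x_k$ as in the definition.

A point $p'\in L_p$ is a limit of points $p_k'\in L_{p_k}$. Since $X$ is Hausdorff at $L$, we have $d(f^{-n_k}p'_k,L)\to0$. So $p'\in\Omega_X(L)$. A point $p'\in W^u(p)$ is a limit of points $p'_k\in W^u(p_k)$ with $d^u(p_k,p_k')$ bounded. Then $d(f^{-n_k}p'_k,x_k)\to0$, so again $p'\in\Omega_X(L)$.

In the second case, suppose that $d^u(p,p')<\mu$, so that we may take $p_k'\in W^u_\mu(p_k)$. Lemma~\ref{l.thin} with $Y=L$ gives $\Delta(f^{-n_k}p_k,f^{-n_k}p_k')\to0$. By \eqref{e.pullback} for $f^{-1}$, we get $s(p_k,\cdot)\le\lambda^{n_k}\mu$ on $W^c_\mu(p_k')$ for large $k$. Hence $s(p,\cdot)$ vanishes near $p'$ in $L_{p'}$, and Lemma~\ref{l.criterion} applies.
\end{proof}

\section{The coherent case}\label{s.coherent}

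This section proves the following.

\begin{prop}\label{p.coherent}
A $cu$-set which is both $s$-coherent and $u$-coherent is Hausdorff.
\end{prop}

Fix such a set $X$. In the next three lemmas, $Y\subset X$ is a non-empty invariant Hausdorff set, and ``thin'' means thin over $Y$.

\subsection{Leaves whose orbits stay near a Hausdorff set}

On a finite piece of orbit near $Y$, it is enough to control the stable width of a leaf at the beginning and its unstable width at the end.

\begin{lemma}\label{l.finite}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $x\in M$ and $y_a,\dots,y_b\in Y$ satisfy $d(y_n,f^nx)\le\delta$ for $a\le n\le b$, and
$$\Delta^s(y_a,f^ax)\le\delta,\qquad\Delta^u(y_b,f^bx)\le\delta .$$
Then $f^nL_x\subset B(L_{y_n},\eps)$ for $a\le n\le b$.
\end{lemma}

\begin{proof}
Assume $\eps\le\mu$. Let $x_t$ be a center path starting at $x$, and let $y_n(t)$ be the follower of $f^nx_t$ from $y_n$. Write $s_n(t)$ and $u_n(t)$ for the values of $s$ and $u$ at $(y_n(t),f^nx_t)$. At $t=0$ they are at most $C\delta$. Consider an interval $[0,T]$ on which all these followers exist and satisfy $s_n,u_n\le\eps/2$.

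On this interval, $(fy_n(t),y_{n+1}(t))$ is an admissible path in $Y$. Its two starting points are at distance at most $2C(K+1)\delta$. By Lemma~\ref{l.thin}, the distance from $y_{n+1}(t)$ to $W^c_{Cr}(fy_n(t))$ is bounded by a quantity that depends only on $\delta$ and tends to $0$ with $\delta$. By (P1), (P2) and the uniform continuity of $s$ and $u$, we obtain
$$s_{n+1}(t)\le\lambda s_n(t)+\eta,\qquad u_n(t)\le\lambda u_{n+1}(t)+\eta,$$
where $\eta=\eta(\delta)\to0$ as $\delta\to0$.

By hypothesis $s_a(t)\le\delta$ and $u_b(t)\le\delta$. Hence $s_n(t),u_n(t)\le\delta+2\eta$, which is less than $\eps/2$ if $\delta$ is small. So the interval can be extended to the whole path, and $d(y_n(t),f^nx_t)\le\eps$ for all $t$.
\end{proof}

Coherence allows us to pass to infinite pieces of orbit. Let $Y_\eta$ be the union of the leaves all of whose iterates are $\eta$-thin. It is compact and invariant.

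\begin{lemma}\label{l.full}
If $\eta>0$ is small, then $Y_\eta$ is Hausdorff. Moreover, there is $\delta>0$ such that $Y_\eta$ contains every point of $X$ whose whole orbit lies in $B(Y,\delta)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.thin}, if $\eta\le\mu$ is small, then $\Delta(x,y)\le\mu$ for all $x,y\in Y_\eta$ with $d(x,y)\le\eta$. If $d(f^kx,f^ky)\le\eta$ for $|k|\le n$, the two parts of Lemma~\ref{l.transport} give $\Delta(x,y)\le\lambda^n\mu$. By \eqref{e.follow}, $Y_\eta$ is Hausdorff.

Now let $x\in X$ and $y_n\in Y$ satisfy $d(y_n,f^nx)\le\delta$ for all $n\in\mathbb Z$. It suffices to show that $L_x$ is $\eta$-thin. Fix $N\geq 1$. Define $x'$ by $f^Nx'=[y_N,f^Nx]$. Then define $x''$ by letting $f^{-N}x''$ be the point of
$$W^s_{r_0}(f^{-N}x')\cap W^u_{r_0}(W^c_{r_0}(y_{-N})).$$
This point lies in $X$. By Lemma~\ref{l.product},
$$d(y_n,f^nx'')\le4C^2\delta\ \text{ for }|n|\le N,\qquad d(x,x'')\le3C^2\delta\lambda^N.$$
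By construction $s(y_{-N},f^{-N}x'')=0$ and $u(y_N,f^Nx'')=0$. Since $X$ is coherent on both sides,
$$\Delta^s(y_{-N},f^{-N}x'')=\Delta^u(y_N,f^Nx'')=0.$$
If $\delta$ is small, independently of $N$, Lemma~\ref{l.finite} gives $L_{x''}\subset B(L_{y_0},\eta)$. Letting $N\to\infty$, we get $L_x\subset B(L_{y_0},\eta)$.
\end{proof}

\begin{lemma}\label{l.half}
For every $\eps>0$ there is $\delta>0$ with the following property. If a leaf $L\subset X$ satisfies $f^nL\subset B(Y,\delta)$ for all $n\ge0$, then $f^nL$ is $\eps$-thin for all large $n$. The same holds for negative iterates.
\end{lemma}

\begin{proof}
Take $\eta\le\eps/2$ as in Lemma~\ref{l.full}. Let $q\in L$, and choose $y\in Y$ with $d(y,q)\le\delta$. There is a point $w\in W^s_{C\delta}(q)\cap W^u_{C\delta}(L_y)$. It lies in $X$, and its whole orbit lies in $B(Y,2C\delta)$. So $w\in Y_\eta$ if $\delta$ is small.

By $s$-coherence, a neighborhood of $q$ in $L$ lies in $W^s_{r_0}(L_w)$. By Lemma~\ref{l.gluing}, $f^nL$ is $\eta$-thin over $Y_\eta$ for large $n$. Hence it is $2\eta$-thin over $Y$.

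For negative iterates, use the point $w=[y,q]$, which lies in $W^u(q)\subset X$, and use $u$-coherence.
\end{proof}

\subsection{Proof of Proposition~\ref{p.coherent}}

Suppose that $X$ is not Hausdorff. Consider the compact invariant saturated subsets of $X$ which are not Hausdorff. The intersection $Y$ of a decreasing chain of such sets is not Hausdorff either. Indeed, otherwise some member of the chain would lie in $B(Y,\delta)$, hence in $Y_\eta$, and it would be Hausdorff by Lemma~\ref{l.full}. By Zorn's lemma there is a minimal such set $Z$.

Let $Y$ be the closure of the union of the leaves at which $Z$ is not Hausdorff. This set is non-empty, invariant and saturated. It misses $Z^{\reg}$, so $Y\ne Z$. By minimality, $Y$ is a Hausdorff set. We will show that $Z$ is Hausdorff at every leaf of $Y$, which is a contradiction.

Fix $\eps>0$. By Lemmas~\ref{l.thin} and~\ref{l.finite}, there is $\delta>0$ such that:
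\begin{itemize}
\item[$(*)$] if $a\le0\le b$, if $f^nL\subset B(Y,\delta)$ for $a\le n\le b$, and if $f^aL$ and $f^bL$ are $\delta$-thin, then $L$ is $\eps$-thin.
\end{itemize}
Let $\delta'\le\delta$ be given by Lemma~\ref{l.half} for $\delta/2$. Let $A$ be the union of the leaves of $Z$ which contain a point at distance at least $\delta'$ from $Y$. This set is disjoint from $Y$. It is compact, because $Z$ is Hausdorff at every leaf outside $Y$.

Let $x_k\in Z$ converge to $p\in Y$. We claim that for large $k$ there is $b\ge0$ such that $f^nL_{x_k}\subset B(Y,\delta')$ for $0\le n\le b$ and $f^bL_{x_k}$ is $\delta$-thin. It suffices to prove this along a subsequence of any given subsequence.

Let $b_k$ be the first $n\ge0$ with $f^nx_k\in A$. Since $Y$ is invariant, $b_k\to\infty$. If $b_k=\infty$, the claim follows from Lemma~\ref{l.half}. Otherwise we may assume that $f^{b_k}x_k\to q\in A$. Then $f^{-n}L_q\subset B(Y,\delta')$ for all $n\ge1$. By Lemma~\ref{l.half}, $f^{-m}L_q$ is $\delta/2$-thin for some $m\ge1$. Since $Z$ is Hausdorff at $L_q$, the leaf $f^{b_k-m}L_{x_k}$ is $\delta$-thin for large $k$. This proves the claim, with $b=b_k-m$.

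The same argument in negative time provides $a\le0$. By $(*)$, $L_{x_k}$ is $\eps$-thin for large $k$. Since $\eps$ is arbitrary and $Y$ is Hausdorff, $L_{x_k}\to L_p$. \qed

\section{The volume of the leaves in a Hausdorff attractor}\label{s.volume}

A Hausdorff set which is not a manifold may contain leaves of arbitrarily large volume. The dynamics excludes this for $cu$-sets.

\begin{prop}\label{p.volume}
The leaves of a Hausdorff $cu$-set $\Lambda$ have bounded volume.
\end{prop}

By Lemma~\ref{l.criterion}, $\Lambda$ is coherent on both sides. Fix $0<\eps\le\mu$ such that $\Delta(x,y)\le\mu$ for all $x,y\in\Lambda$ with $d(x,y)\le\eps$. Put
$$J_n(x)=\vol(f^nL_x)/\vol(L_x).$$

\begin{lemma}\label{l.degree}
There is $C_1\geq1$ such that $J_n(y)\le C_1J_n(x)$ whenever $x,y\in\Lambda$ and either $y\in W^s_\eps(x)$ and $n\ge0$, or $y\in W^u_\eps(x)$ and $n\le0$.
\end{lemma}

\begin{proof}
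We treat the first case. Consider the compact set of aligned pairs in $L_x\times L_y$ with $s,u\le2\mu$, and let $\hat L$ be the component of $(x,y)$. By the two forms of Lemma~\ref{l.product}, aligned pairs locally form a graph over each factor. By coherence and the choice of $\eps$, every $(x',y')\in\hat L$ satisfies $y'\in W^s_\mu(x')$. So $\hat L$ is a closed manifold which covers $L_x$ and $L_y$, with some finite degrees $k$ and $k'$.

Pull the metrics of the two leaves back to $\hat L$. By Lemma~\ref{l.product}, a ball of radius $\mu$ for one metric lies in a ball of radius $2C\mu$ for the other. Comparing maximal separated sets, we find that the ratio of $k\vol(L_x)$ and $k'\vol(L_y)$ lies between two positive constants independent of $x$ and $y$.

For $n\ge0$ the same estimate applies to $(f^n\times f^n)(\hat L)$, which covers $f^nL_x$ and $f^nL_y$ with the same degrees $k$ and $k'$. Dividing the two estimates proves the lemma.
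\end{proof}

\begin{lemma}\label{l.growth}
There is $C_2$ such that $J_n(x)\le C_2$ for all $x\in\Lambda$ and $n\ge0$.
\end{lemma}

\begin{proof}
We first show that $J_m(x)\le C_1^2$ if $m\ge1$ and $d(f^mx,x)\le\eps/2C$. The idea is to repeat this piece of orbit infinitely often in the past.

Let $\Sigma=W^s_\eps(x)\cap\Lambda$. For $z\in\Sigma$ we have $d(f^mz,x)\le\eps/C$. Let $\Phi(z)$ be the point of $W^s_\eps(x)\cap W^u_\eps(W^c_\eps(f^mz))$. Then $\Phi$ is a continuous map of the compact set $\Sigma$ into itself.

Put $\varphi(z)=\inf_{n\ge0}J_{-n}(z)$. This number depends only on $L_z$. It lies in $(0,1]$, because $L_z$ has finite volume and the volumes of leaves are bounded below. By Lemma~\ref{l.degree},
$$\varphi(\Phi(z))\le C_1\varphi(f^mz)\le C_1\frac{\varphi(z)}{J_m(z)}\le\frac{C_1^2}{J_m(x)}\,\varphi(z).$$
A point $z_*\in\bigcap_k\Phi^k(\Sigma)$ therefore satisfies $0<\varphi(z_*)\le(C_1^2/J_m(x))^k$ for all $k$. Hence $J_m(x)\le C_1^2$.

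Now partition $M$ into $N$ sets of diameter at most $\eps/2C$. Given a finite piece of orbit, go to its last visit to the set in which it starts, make one more step, and repeat. This cuts it into at most $N$ returns as above and at most $N$ single steps. So $C_2=(C_1^2K^{\dim M})^N$ works.
\end{proof}

\begin{lemma}\label{l.unstablevolume}
The function $y\mapsto\vol(L_y)$ is locally bounded on each unstable leaf in $\Lambda$.
\end{lemma}

\begin{proof}
Let $b\in\Lambda$. Choose $\rho\le\mu$ so that the discs $W^u_\rho(z)$, $z\in L_b$, are pairwise disjoint. Let $V_0$ be a small open ball around $b$ in $W^u(b)$. For $y\in V_0$ we have $\Delta^s(b,y)=0$ and $\Delta(b,y)<\rho$. So $L_y\subset W^u_\rho(L_b)$, and the projection $L_y\to L_b$ along these discs is a finite covering.

Thus every loop $\gamma$ in $L_b$ based at $b$ has a holonomy map $h_\gamma$, which is defined on all of $V_0$ and fixes $b$. The union $V=\bigcup_\gamma h_\gamma(V_0)$ is a connected open subset of $W^u(b)$. The group $\pi_1(L_b,b)$ acts on $V$ by homeomorphisms, with finite orbits. By Theorem~\ref{t.montgomery}, it acts through a finite group. The degrees of the coverings $L_y\to L_b$ are therefore bounded. As in the proof of Lemma~\ref{l.degree}, so are the volumes.
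\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.volume}]
Take a finite $\eps/C$-dense set $\{b_i\}$ in $\Lambda$. By Lemma~\ref{l.unstablevolume}, the volume is bounded by some $v_0$ on $\bigcup_iW^u_\eps(b_i)$. Let $x\in\Lambda$. For every $n\geq0$, one of the discs $W^u_\eps(b_i)$ meets $W^s_\eps(f^{-n}L_x)$ at some point $w_n$. Then $d(f^nw_n,L_x)\to0$, and $\vol(f^nL_{w_n})\le C_2v_0$ by Lemma~\ref{l.growth}. Lower semicontinuity gives $\vol(L_x)\le C_2v_0$.
\end{proof}

\section{Regular leaves in the basin of a Hausdorff attractor}\label{s.counting}

The next statement takes the place of Lemma~\ref{l.half} when coherence is not known.

\begin{prop}\label{p.basin}
Let $L$ be a regular leaf of a $cu$-set $X$, and suppose that $\Lambda=\Omega_X(L)$ is Hausdorff. Then, for every $\delta>0$, the leaf $f^nL$ is $\delta$-thin over $\Lambda$ for all large $n$.
\end{prop}

The idea is to estimate the size of $f^nU$ in two ways, where $U$ is a product neighborhood of $L$. Since the leaves of $\Lambda$ have bounded volume, this size is at most a constant times the volume of the $n$-th image of an unstable disc in $U$. On the other hand, an unstable disc meets each leaf of $U$ at most once. If all leaves of $f^nU$ were large, the size would exceed that volume by a large factor.

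\subsection{Choice of constants}

Put $\delta_0=\mu/(10C^2)$. After replacing $L$ by a positive iterate, we may assume that $L$ lies in the interior of $B(\Lambda,\delta_0)$. We choose $0<\rho\le\mu$, then a saturated open neighborhood $U\subset B(\Lambda,\delta_0)$ of $L$ in $X$, and $0<\eps\le\mu/3$, such that:
\begin{itemize}
\item[(i)] two points of one leaf in $U$ at distance at most $4\rho$ are at center distance at most $r$;
\item[(ii)] $\Delta(x,y)\le\rho$ for $x,y\in U$ with $d(x,y)\le3\eps$;
\item[(iii)] $\Delta(x,y)\le\mu/2$ for $x,y\in\Lambda$ with $d(x,y)\le3\eps$.
\end{itemize}
Item (i) comes from the product structure in Theorem~\ref{t.epstein}. Items (ii) and (iii) come from Lemma~\ref{l.thin}, with $Y=L$ and $Y=\Lambda$. The neighborhood $U$ can be taken arbitrarily small. By Lemma~\ref{l.attractor}, $f^nU\subset B(\Lambda,2^{-n}\delta_0)$.

Choose $0<\rho'\le\rho$ with $X\cap B(L,2\rho')\subset U$, and put $U'=X\cap B(L,\rho')$. Then $W^u_{\rho'}(x)\subset U$ for $x\in U'$. Define
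$$V_n=\sup_{x\in U'}\vol^u\bigl(f^nW^u_{\rho'}(x)\bigr),$$
where $\vol^u$ is the volume in unstable leaves. Below, $O(\cdot)$ refers to constants that may depend on all these choices, but not on $n$.

By Proposition~\ref{p.volume}, the leaves $S\subset\Lambda$ have bounded volume. This has two consequences.
\begin{itemize}
\item[(a)] A stable leaf meets $S$ in $O(1)$ points.
\item[(b)] An unstable ball of radius $\mu$ meets $W^s_\mu(S)$ in $O(1)$ points.
\end{itemize}
For (a), take finitely many intersection points and iterate until they lie in one stable ball of radius $\mu$. The center balls of radius $\mu$ around them are then disjoint and lie in one leaf of $\Lambda$. For (b), cover $S$ by $O(1)$ center balls of radius $\mu$ and apply the uniqueness in Lemma~\ref{l.product}.

\subsection{The upper bound}

\begin{lemma}\label{l.upper}
There is $C_3$ such that, for all large $n$, the set $f^nU$ is a union of at most $C_3V_n$ classes with the following property. If $p$ and $p'$ are in the same class, there are $\bar p\in W^c_\eps(p)$ and $\bar p'\in W^c_\eps(p')$ such that
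\begin{equation}\label{e.bowen}
d(f^{-k}\bar p,f^{-k}\bar p')\le3\eps\qquad\text{for }0\le k\le n.
\end{equation}
\end{lemma}

\begin{proof}
Fix a finite $\eps/2C$-dense set $A\subset\Lambda$. If $n$ is large, every $p\in f^nU$ is within $\eps/C$ of some $a\in A$. By Lemma~\ref{l.product} there are
$$\bar p\in W^c_\eps(p)\quad\text{and}\quad q\in W^u_\eps(\bar p)\cap W^s_\eps(a).$$
Put $z=f^{-n}q$. Then $z\in W^s(f^{-n}a)$, and $d(z,\Lambda)\le2\delta_0$ for large $n$. If two points $p,p'$ give the same $a$ and satisfy $d^s(z,z')\le\eps$, then \eqref{e.bowen} holds. So it suffices to fix $a$ and cover the resulting points $z$ by $O(V_n)$ sets of stable diameter at most $\eps$.

Fix a finite $\delta_0$-dense set $\{c_\beta\}$ in $\Lambda$. Since $\Lambda=\Omega_X(L)$, there are $x_\beta\in U'$ and integers $m_\beta\geq0$ such that the points $e_\beta=f^{m_\beta}x_\beta$ satisfy
$$d(e_\beta,c_\beta)\le\delta_0,\qquad W^u_{2\mu}(e_\beta)\subset f^{m_\beta}W^u_{\rho'}(x_\beta).$$
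These choices do not depend on $n$. Given $z$, choose $\beta$ with $d(z,c_\beta)\le3\delta_0$. Let $b\in\Lambda$ be the point of $W^s_{r_0}(z)\cap W^u_{r_0}(W^c_{r_0}(c_\beta))$, and let $(b',v)$ be the decomposition of $(b,e_\beta)$. By Lemma~\ref{l.product} and the choice of $\delta_0$,
$$z\in W^s_\mu(b),\qquad b'\in W^c_\mu(b),\qquad v\in W^s_\mu(b')\cap W^u_\mu(e_\beta).$$
For fixed $a$ and $\beta$, we count in turn the possible $v$, $b'$, $b$ and $z$.

\emph{There are $O(V_n)$ possible points $v$.} For large $n$ we have $f^nb\in W^s_{2\eps}(a)$. By (iii), the $s$-coherence of $\Lambda$ and \eqref{e.follow}, we get $f^nL_b\subset W^s_{\mu/2}(L_a)$. Hence
$$f^nv\in W^s_\mu(L_a)\cap f^nW^u_\mu(e_\beta).$$
The unstable $\mu$-neighborhood of $f^nW^u_\mu(e_\beta)$ lies in $f^{n+m_\beta}W^u_{\rho'}(x_\beta)$, whose volume is $O(V_n)$. So $f^nW^u_\mu(e_\beta)$ is covered by $O(V_n)$ unstable balls of radius $\mu$, and (b) applies.

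\emph{The point $v$ determines $b'$.} We have $s(c_\beta,b)=0$, so $s(c_\beta,b')=0$ by the $u$-coherence of $\Lambda$. Thus $b'$ is the unique point of $W^s_{r_0}(v)\cap W^u_{r_0}(W^c_{r_0}(c_\beta))$.

\emph{Given $b'$, there are $O(1)$ possible points $b$.} This follows from (a), since $b\in L_{b'}\cap W^s(f^{-n}a)$.

Finally, $z$ lies in $W^s_\mu(b)$, which is covered by $O(1)$ sets of stable diameter at most $\eps$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{l.lower}
There is $R$ such that, for all large $n$, some leaf in $f^nU$ has intrinsic diameter at most $2R$.
\end{lemma}

\begin{proof}
Choose a disc $D=W^u_{\rho'}(x)$, with $x\in U'$, such that $\vol^u(f^nD)\ge V_n/2$. Let $\{q_i\}$ be a maximal subset of $f^nD$ whose points are at unstable distance at least $r$ from each other. It has at least $cV_n$ elements, where $c>0$ does not depend on $n$. Fix an integer $R>C_3/c$.

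Suppose that every $L_{q_i}$ has diameter more than $2R$. For $1\le j\le R$, choose $p_{ij}\in L_{q_i}$ with $d^c(p_{ij},q_i)=j$. There are more than $C_3V_n$ pairs $(i,j)$. So there are $(i,j)\ne(i',j')$ such that $p=p_{ij}$ and $p'=p_{i'j'}$ lie in the same class of Lemma~\ref{l.upper}. Let $\bar p,\bar p'$ satisfy \eqref{e.bowen}. Let $y_t$, $t\in[0,1]$, be a center path from $\bar p$ to $q_i$ of length at most $R+1$.

If $n$ is large, the follower $x_t$ of $y_t$ from $\bar p'$ exists on $[0,1]$ and satisfies $s,u\le\mu$. Indeed, suppose that this fails for arbitrarily large $n$, and stop the paths when $\max(s,u)$ reaches $\mu$. The paths $y_t$ have bounded length, so we may take them equicontinuous. The followers are then equicontinuous too, by their local formula. Since $f^nU$ converges to $\Lambda$, a limit of these paths contradicts (iii).

By \eqref{e.bowen} and (ii), the second part of Lemma~\ref{l.transport} applies to $(\bar p',\bar p)$. At the endpoint, with $w=[x_1,q_i]$, we obtain for large $n$
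$$d^s(f^{-n}x_1,f^{-n}w)\le\rho,\qquad d^u(f^{-n}w,f^{-n}q_i)\le\lambda^n\mu\le\rho .$$
Both $f^{-n}q_i$ and $f^{-n}q_{i'}$ lie in $D$. So $f^{-n}x_1$ is within $4\rho$ of $f^{-n}q_{i'}$, and it lies on the same leaf. By (i), $f^{-n}x_1\in W^c_r(f^{-n}q_{i'})$. Therefore $(f^{-n}x_1,f^{-n}w)$ is the decomposition of $(f^{-n}q_{i'},f^{-n}q_i)$. But the two points of this pair lie in one small unstable disc. By uniqueness,
$$x_1=w=q_{i'}.$$
Thus $d^u(q_{i'},q_i)\le\mu<r$, and so $i=i'$.

Now $x_1=y_1$. By the uniqueness of followers, applied to the reversed path, $x_t=y_t$ for all $t$. In particular $\pi(\bar p',\bar p)=\bar p$. It follows that
$$|j-j'|\le d^c(p,p')\le(3C+2)\eps<1,$$
so $j=j'$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{p.basin}}

Let $R$ and $\delta$ be given. By continuity of the foliation, a leaf of diameter at most $2R$ which passes close enough to $\Lambda$ is $\delta$-thin over $\Lambda$. Apply Lemma~\ref{l.lower} to smaller and smaller neighborhoods $U$. This gives leaves $L_k\to L$ and integers $n_k\to\infty$ such that $f^{n_k}L_k$ is $1/k$-thin over $\Lambda$.

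Let $q\in L$, and choose $q_k\in L_k$ converging to $q$. By Lemma~\ref{l.attractor}, $q_k\in W^s_\mu(b_k)$ for some $b_k\in\Lambda$. We may assume that $b_k\to b$. By Lemma~\ref{l.thin}, $\Delta(f^{n_k}b_k,f^{n_k}q_k)\to0$. So \eqref{e.pullback} gives $u(b_k,\cdot)\le\lambda^{n_k}\mu$ on $W^c_\mu(q_k)$ for large $k$. In the limit, $u(b,\cdot)$ vanishes on a neighborhood of $q$ in $L$. This neighborhood lies in $W^s_{r_0}(L_b)$, and Lemma~\ref{l.gluing} concludes. \qed

\section{Uniform compactness: proof of Theorem~\ref{t.main}}\label{s.proof}

We now deduce coherence from Proposition~\ref{p.basin}, by induction over the finitely many $cu$-sets.

\begin{lemma}\label{l.dense}
Let $X$ be a $cu$-set. Suppose that for every regular leaf $L$ of $X$, the set $\Omega_X(L)$ is Hausdorff or equal to $X$. Then $X$ is $s$-coherent.
\end{lemma}

\begin{proof}
Let $O$ be the union of the regular leaves whose limit set is Hausdorff. It is open in $X$. Indeed, by Lemmas~\ref{l.attractor} and~\ref{l.limit}, $\Omega_X(L')\subset\Omega_X(L)$ for every leaf $L'\subset X$ close enough to a regular leaf $L$.

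Let $V$ be a non-empty saturated open subset of $X$ whose closure lies in $X^{\reg}$. If $\Omega_X(L)=X$, then there are leaves arbitrarily close to $L$ which are mapped into $V$ by arbitrarily high iterates. So, for every $m$, the open set $O\cup\bigcup_{n\ge m}f^{-n}V$ is dense in $X$. The intersection $G$ of these sets is residual in $X$.

Consider the locally compact space
$$P=\{(x,y)\in X\times X: y\in W^s(x),\ d^s(x,y)<\mu\}.$$
Its two projections to $X$ are open maps. To see this, let $(x,y)\in P$ and let $x'\in X$ be close to $x$. By Lemma~\ref{l.product}, $W^s_{r_0}(x')$ meets $W^u_{r_0}(W^c_{r_0}(y))\subset X$ at a point close to $y$. By Baire's theorem, $P\cap(G\times G)$ is therefore dense in $P$.

Let $(x,y)\in P\cap(G\times G)$. We claim that $\liminf_{n\to+\infty}\Delta(f^nx,f^ny)=0$. Suppose first that the forward orbit of $x$ or of $y$ visits $V$ infinitely often. Along a subsequence, $f^nx$ and $f^ny$ then converge to one point $p\in X^{\reg}$, and Lemma~\ref{l.thin} applies with $Y=L_p$. Otherwise $x$ and $y$ both lie in $O$. By Proposition~\ref{p.basin}, Lemma~\ref{l.thin} then applies with $Y=\Omega_X(L_x)\cup\Omega_X(L_y)$. This proves the claim.

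By \eqref{e.pullback}, $u(x,\cdot)$ vanishes on $W^c_\mu(y)$. By density and continuity, $u(x,\cdot)$ vanishes near $y$ in $L_y$ for every $(x,y)\in P$. Lemma~\ref{l.criterion} concludes.
\end{proof}

\begin{prop}\label{p.onesided}
Every $u$-coherent $cu$-set is Hausdorff.
\end{prop}

\begin{proof}
Otherwise, by Lemma~\ref{l.attractor}, there is a counterexample $X$ which is minimal for inclusion. By Lemma~\ref{l.limit} and minimality, each $\Omega_X(L)$ is Hausdorff or equal to $X$. So $X$ is $s$-coherent by Lemma~\ref{l.dense}. Then $X$ is Hausdorff by Proposition~\ref{p.coherent}, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
For every regular leaf $L$ of $M$, the set $\Omega_M(L)$ is Hausdorff, by Lemma~\ref{l.limit} and Proposition~\ref{p.onesided}. By Lemma~\ref{l.dense}, $M$ is $s$-coherent. The same argument for $f^{-1}$ shows that $M$ is $u$-coherent. So $M$ is Hausdorff by Proposition~\ref{p.coherent}, and its leaves have bounded volume by Proposition~\ref{p.volume}.
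\end{proof}

\section{Comments and open questions}\label{s.comments}

Pugh's problem, as formulated in \cite{G11}, has a second part, which Theorem~\ref{t.main} does not settle. It asks whether some finite cover of $f$ fibers over an Anosov diffeomorphism, with the center leaves as fibers. The holonomy groups are now known to be finite, so the next step would be the following.

\begin{question}
Does a compact invariant center foliation always lift to a foliation with trivial holonomy on some finite cover of $M$?
\end{question}

Our proof works with one given foliation, and it does not compare two foliations tangent to $E^c$. Bohnet and Bonatti \cite{BB16} asked whether two uniformly compact invariant center foliations must coincide. Martinchich \cite{M22} proved that they do when $\dim E^c=1$. By Theorem~\ref{t.main}, a partially hyperbolic diffeomorphism therefore has at most one invariant center foliation by circles. We do not know the answer for higher-dimensional center.

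\begin{thebibliography}{RRU07}

\bibitem[B13]{B13} D.~Bohnet, \emph{Codimension-1 partially hyperbolic diffeomorphisms with a uniformly compact center foliation}, J. Mod. Dyn. \textbf{7} (2013), 565--604.

\bibitem[BB16]{BB16} D.~Bohnet and C.~Bonatti, \emph{Partially hyperbolic diffeomorphisms with a uniformly compact center foliation: the quotient dynamics}, Ergodic Theory Dynam. Systems \textbf{36} (2016); arXiv:1210.2835.

\bibitem[C14]{C14} P.~D.~Carrasco, \emph{Normally hyperbolic circle foliations}, arXiv:1406.5259.

\bibitem[C15]{C15} P.~D.~Carrasco, \emph{Compact dynamical foliations}, Ergodic Theory Dynam. Systems \textbf{35} (2015), 2474--2498.

\bibitem[DM20]{DM20} V.~De Martino and S.~Martinchich, \emph{Codimension one compact center foliations are uniformly compact}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 2349--2367.

\bibitem[E72]{E72} D.~B.~A.~Epstein, \emph{Periodic flows on three-manifolds}, Ann. of Math. \textbf{95} (1972), 66--82.

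\bibitem[E76]{E76} D.~B.~A.~Epstein, \emph{Foliations with all leaves compact}, Ann. Inst. Fourier \textbf{26} (1976), 265--282.

\bibitem[EV78]{EV78} D.~B.~A.~Epstein and E.~Vogt, \emph{A counterexample to the periodic orbit conjecture in codimension 3}, Ann. of Math. \textbf{108} (1978), 539--552.

\bibitem[G11]{G11} A.~Gogolev, \emph{Partially hyperbolic diffeomorphisms with compact center foliations}, J. Mod. Dyn. \textbf{5} (2011), 747--769.

\bibitem[HPS77]{HPS77} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[M22]{M22} S.~Martinchich, \emph{Global stability of discretized Anosov flows}, arXiv:2204.03825.

\bibitem[Mo37]{Mo37} D.~Montgomery, \emph{Pointwise periodic homeomorphisms}, Amer. J. Math. \textbf{59} (1937), 118--120.

\bibitem[RRU07]{RRU07} F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz and R.~Ures, \emph{A survey of partially hyperbolic dynamics}, Fields Inst. Commun. \textbf{51} (2007), 35--87.

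\bibitem[S76]{S76} D.~Sullivan, \emph{A counterexample to the periodic orbit conjecture}, Publ. Math. IH\'ES \textbf{46} (1976), 5--14.

\end{thebibliography}
\end{document}
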